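# Llarull-type rigidity for bands over Einstein and symmetric spaces, in all dimensions and without spin

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chai and Wan proved a rigidity theorem for spectral scalar curvature on bands over round spheres in dimensions three and four. We prove it in every dimension, with no spin assumption, and with the sphere replaced by any closed manifold of nonnegative sectional curvature and parallel positive Ricci tensor. Singular ends are allowed, with no asymptotic hypothesis on the domain. We also prove that every compact symmetric space is length extremal for scalar curvature. This includes all compact Lie groups with bi-invariant metrics. The main tool is a deformation that makes a map arbitrarily contracting and costs at most its energy density in weighted scalar curvature.

## 1. Introduction

All data are smooth. We write $|dF|$ for the Hilbert–Schmidt norm. Boundary mean curvature $H$ is computed with the outward normal $\nu$.

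### 1.1 Known results

Llarull [Ll] proved that a 1-Lipschitz map of nonzero degree from a closed spin manifold with $R\ge n(n-1)$ to the unit sphere is an isometry. Dirac operator methods extend this, under spin hypotheses, to:

- targets with nonnegative curvature operator and nonzero Euler characteristic [GS, Li];
- normal homogeneous spaces of equal rank [Go];
- products of convex hypersurfaces [LZ];
- log-concave warped bands [CZ, BBHW].

These methods need a nonzero index. Gromov asked whether bi-invariant metrics on compact Lie groups are extremal. Sun and Dai [SD] proved this among left-invariant metrics.

Without spin, Llarull's theorem was proved in dimension four in [CWXZ]. Chai and Wan [CW, Theorem 1.4] proved a spectral band theorem for spherical fibres and $n=3,4$. They also treated conical ends, assuming isometric tangent cones and an expansion of the weight, and they expected the tangent cone assumption to be removable [CW, Theorem 1.8].

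Wang, Wang, Xie and Zhu [WWXZ] then proved the theorems of Llarull and Listing for the round sphere in all dimensions without spin, together with scalar-mean rigidity of strictly convex Euclidean domains. Jiang and Wang [JW] treated hyperbolic balls. These non-spin results all rest on maps to round spheres.

### 1.2 New results

Call $(N,g_N)$ **admissible** if it is closed, connected and oriented, with $\sec\ge0$ and $\nabla\mathrm{Ric}=0$. Examples are oriented compact symmetric spaces, oriented closed Einstein manifolds with $\sec\ge0$, and their products.

Fix $n\ge3$ and $0\le\gamma<\frac{2(n-1)}{n-2}$. Put
$$\Lambda(g,u)=\tfrac12R_g-\gamma u^{-1}\Delta_gu,\qquad D=2(n-1)-(n-2)\gamma>0,\qquad E=2n-(n-1)\gamma .$$
Let $b>0$ be a function on an interval $I$ with $(\log b)''<0$, and set
$$\xi=b^{2-\gamma},\qquad h=Db'/b,\qquad \bar g=dt^2+\xi^2g_N\ \text{ on } I\times N .$$
In [CW], $b$ and $h$ are called $u_\xi$ and $m_\xi$. We require each end of $I$ to be of one of two types:

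- *closed*: the endpoint $t_\pm$ belongs to $I$;
- *singular*: $E>0$, and at this end $b\to0$ and $\int b^{-E}dt$ diverges.

Let $\partial I$ be the set of closed ends.

**Theorem A.** *Let $N^{n-1}$ be admissible, and let $(M^n,g)$ be connected and oriented, not necessarily complete. Let $f=(\tau,F):(M,\partial M)\to(I\times N,\partial I\times N)$ be proper and of nonzero degree, with $f^*\bar g\le g$. Suppose $u>0$ satisfies*

*(a) $\Lambda(g,u)\ge\Lambda(\bar g,b)\circ f$ on $M$;*

*(b) $H+\gamma\,\partial_\nu\log u\ge\pm h(t_\pm)$ on $\partial_\pm M=\partial M\cap\tau^{-1}(t_\pm)$, for each closed end.*

*Then equality holds in (a) and (b). If $\gamma>0$, then $u$ is a constant multiple of $b\circ\tau$. If $\mathrm{Ric}_N>0$, then $f$ is a Riemannian covering, and hence an isometry when $N$ is simply connected.*

For $N=S^{n-1}$, $n\in\{3,4\}$ and $I$ compact, this is [CW, Theorem 1.4], with $\gamma\ge0$ as in [CW, §3.1]. If $\gamma<2$, a conical end $\xi\sim ct$ is singular, because $E/(2-\gamma)\ge n$. So the tangent cone hypothesis and the expansion of $u$ in [CW, Theorem 1.8] can both be dropped.

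The upper bound on $\gamma$ cannot be made non-strict. If $D=0$ and $I$ is compact, then $g=4dt^2+\xi^2g_N$, $u=b$ and $f=\mathrm{id}$ satisfy (a) and (b).

For a measure $m=e^{-\phi}dV_g$, let
$$S(g,m)=R_g+2\Delta\phi-|d\phi|^2$$
be Perelman's weighted scalar curvature.

**Theorem B.** *Let $N^n$ be admissible, $n\ge2$. Let $M^n$ be closed, connected and oriented, and let $F:M\to N$ have nonzero degree. If $S(g,m)\ge\operatorname{tr}_gF^*\mathrm{Ric}_N$ everywhere, then equality holds everywhere.*

*In particular, if $F$ is 1-Lipschitz and $R_g\ge R_N$, then $R_g=R_N$. If also $\mathrm{Ric}_N>0$, then $F$ is a Riemannian covering.*

**Corollary C.** *The second paragraph of Theorem B also holds for every oriented normal homogeneous space $N=G/G_0$ with $G$ compact, connected and semisimple.*

This answers Gromov's question for length comparison. To our knowledge, Theorems A and B are new even for spin manifolds, for example when $N=SU(3)$. We make no claim about maps that are only area non-increasing.

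Both theorems follow from the next one, which assumes nothing about the curvature of $M$.

**Theorem D (stretching).** *Let $(N,k)$ be closed, with $\sec_k\ge0$ and $\mathrm{Ric}_k\le\rho k$ for some $\rho<1$. Let $(M,g,m)$ be closed and let $F:M\to N$. For every $\delta>0$ there are a metric $g'\ge g$, a measure $m'$ and a map $F'$ homotopic to $F$ such that, pointwise,*
$$|dF'|_{g'}\le\delta,\qquad S(g',m')\ge S(g,m)-|dF|_g^2 .$$

### 1.3 Method and external input

The following formal computation motivates the proof but is not used in it. Fix $m$, let $\partial_tg=F^*k$, and move $F$ by the weighted harmonic map flow. The Bochner formula of [ES], with a curvature estimate as in [DK], shows that $S-|dF|^2$ increases pointwise. This quantity is familiar from the harmonic Ricci flow [Mü]. We replace the flow by a sequence of scalar elliptic equations that are always solvable.

Enlarging a metric by graphs, one component of a map at a time, while controlling weighted scalar curvature, is not a new idea; see [X, §4]. The new points here are the curved target and the sharp cost $|dF|^2$. For bands we also use the regularized Jang equation of Schoen and Yau [SY].

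Beyond classical elliptic theory and Nash's embedding theorem, we use one result. It is Gromov's cube inequality [Gr], in the weighted form proved in all dimensions by Bi and Zhu.

**Cube inequality** ([BZ, Theorem B], with $Y$ a point and $\lambda=-1$). *Let $X^n$ be compact and oriented, and let $\Phi:(X,\partial X)\to([-1,1]^n,\partial[-1,1]^n)$ have nonzero degree. Let $d_i$ be the distance between the preimages of the $i$-th pair of opposite faces. If $R+2\Delta\phi-\frac n{n+1}|d\phi|^2\ge\sigma$, then $\sigma\le8\pi^2\sum d_i^{-2}$.*

We need only a non-sharp consequence. Suppose $S\ge\sigma$ on $X$, and $\Psi:(X,\partial X)\to(\bar B_\ell,\partial B_\ell)$ is a 1-Lipschitz map of nonzero degree to a Euclidean ball. Then
$$\sigma\ell^2\le8\pi^2n^2.\tag{1.1}$$
Indeed, take $\Phi_i=\vartheta(\sqrt n\,\Psi_i/\ell)$, where $\vartheta$ is odd, nondecreasing, 2-Lipschitz and equal to $1$ on $[1,\infty)$. Then $d_i\ge\ell/\sqrt n$.

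## 2. Three lemmas on graphs

Let $(M^n,g,m)$ be closed. A *profile* is a positive function $w$ on $[0,\infty)$, constant near $0$, with $0\le pw'(p)\le w(p)$. Given a function $U$ on $M$, put
$$p=|dU|,\quad X=w(p)\,dU,\quad y=(1+|X|^2)^{-1/2},\quad Z=yX^\sharp,\quad z=|Z|,$$
$$J=\operatorname{div}_mZ,\qquad g^+=g+X\otimes X .$$
Then $y^2+z^2=1$ and $(g^+)^{-1}=g^{-1}-Z\otimes Z$. The operator $\operatorname{div}_m$ on vector fields depends only on $m$.

**Lemma 1.** *We have*
$$S(g^+,m)\ge S(g,m)+J^2+2Z(J)+w^2y^4|\nabla^2U|^2 .$$
*If $w\equiv1$ and $m=dV_g$, the last term may be replaced by $J^2/(n-1+y^2)$.*

*Proof.* The claim is trivial in the interior of $\{p=0\}$. By continuity it suffices to work where $p>0$.

For an orthonormal frame with $[e_i,e_j]=\sum c_{ijl}e_l$, the standard frame formula for scalar curvature gives
$$S=-\sum_i\big[(\operatorname{div}_me_i)^2+2e_i(\operatorname{div}_me_i)\big]-\tfrac14\sum c_{ijl}^2-\tfrac12\sum c_{ijl}c_{ilj}.\tag{2.1}$$
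It follows by summing the identity $\mathrm{Ric}(e,e)=\operatorname{div}\nabla_ee-e(\operatorname{div}e)-\operatorname{tr}(\nabla e\circ\nabla e)$ over the frame and using Koszul's formula.

Take $e_1=\nabla U/p$. Then $ye_1,e_2,\dots,e_n$ is orthonormal for $g^+$. Write $\mathcal A(V)=(\operatorname{div}_mV)^2+2V(\operatorname{div}_mV)$. Differentiating $y^2+z^2=1$ twice gives
$$\mathcal A(ye_1)+\mathcal A(ze_1)=\mathcal A(e_1)-(e_1y)^2-(e_1z)^2 .$$

Let $j,l\ge2$. Then $c_{jl1}=0$, $c_{1j1}=-e_j\log p$, and the symmetric part of $c_{1jl}$ is $-U_{jl}/p$. So the terms containing the index $1$ in the last two sums of (2.1) contribute
$$-p^{-2}\sum U_{jl}^2-\sum(e_j\log p)^2 .$$
In the new frame, $c_{1jl}$ is multiplied by $y$ and $c_{1j1}$ becomes $-e_j\log(yp)$. The terms without the index $1$ are unchanged.

Put $\alpha=1+pw'/w\in[1,2]$. As functions of $p$, we have $py'/y=-\alpha z^2$, $pz'/z=\alpha y^2$ and $z/p=wy$. Hence
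$$S(g^+,m)-S(g,m)-\mathcal A(Z)=w^2y^2\Big[\alpha^2y^2U_{11}^2+\alpha(2-\alpha z^2)\sum_{j\ge2}U_{1j}^2+\sum_{j,l\ge2}U_{jl}^2\Big].$$
Since $\alpha(2-\alpha z^2)\ge2y^2$, the first claim follows. In the second case $J=y^3U_{11}+y\sum_{j\ge2}U_{jj}$, and we apply Cauchy–Schwarz. ∎

**Lemma 2.** *For every vector field $Y$ there is a measure $m'$ with*
$$S(g,m')\ge S(g,m)+2\operatorname{div}_mY-|Y|^2 .$$

*Proof.* For $\varphi>0$,
$$S(g,\varphi^2m)=S(g,m)-4\varphi^{-1}\Delta_m\varphi.\tag{2.2}$$
The operator $-4\Delta_m-2\operatorname{div}_mY+|Y|^2$ has quadratic form $\int|2\nabla\varphi+\varphi Y|^2dm\ge0$. Take $\varphi$ to be a positive first eigenfunction on each component. ∎

**Lemma 3.** *Let $\beta$ be a diffeomorphism from an open interval onto $\mathbb R$, with $\beta(0)=0$ and $\beta'\ge\kappa>0$. For all $F,\lambda\in C^\infty(M)$, the equation*
$$\operatorname{div}_mZ=\beta(U-F)+\lambda(n-1+y^2)$$
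*has a smooth solution $U$.*

*Proof.* We use the continuity method with data $(tF,t\lambda)$, starting from $U=0$. The equation is elliptic, since $z'>0$ and $z/p>0$. Its linearization is invertible, since $\beta'>0$.

At a maximum of $U-F$ we have $dU=dF$ and $\nabla^2U\le\nabla^2F$, so $\beta(U-F)\le C$. The minimum is treated in the same way. Thus $U-F$ stays in a compact subinterval of the domain of $\beta$.

At a positive maximum of $p$, put $e=\nabla U/p$. The Bochner identity gives
$$e(\operatorname{div}_mZ)=z'\nabla^2p(e,e)+\tfrac zp\operatorname{tr}_{e^\perp}\nabla^2p-\tfrac z{p^2}|\nabla^2U|^2-z(\mathrm{Ric}+\nabla^2\phi)(e,e)\le C .$$
If $p\ge|dF|$, the $e$-derivative of the right side of the equation is at least $\kappa(p-|dF|)-C$. So $p$ is bounded.

The interior Hölder gradient estimate and Schauder theory [GT, Chapters 13 and 6] now bound all derivatives. ∎

## 3. Proof of Theorem D

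Embed $(N,k)$ isometrically in $\mathbb R^K$. Let $\mathrm{II}$ be the second fundamental form and $\Pi$ the nearest-point projection. Choose $r>0$ and $C_0\ge1$ so that, whenever $x\in N$ and $\max_a|v^a|\le2r$, the map $\Pi$ is smooth near $x+v$ and
$$\|d\Pi_{x+v}\|_{\rm op}^2\le1+C_0|v|\le4 .$$
Fix $A=\max(16\sqrt K/r^2,\ 2KC_0^2)$.

For $\eta\in(0,1)$, choose a nondecreasing function $w$ such that
$$w=1\text{ on }[0,1],\qquad w=A\text{ on }[p_*,\infty),\qquad pw'(p)\le\eta .$$
Here $p_*$ depends on $\eta$. For $\varepsilon\in(0,1)$, put
$$P(t)=\int_0^t2xw(x)\,dx,\qquad L=\frac{4\sqrt K}{\varepsilon A}.$$

**Proposition 4.** *There are $\eta,\varepsilon,c>0$, depending only on $N\subset\mathbb R^K$, $\rho$ and $n=\dim M$, with the following property. If $|dF|_g\le L$, then there are $\tilde g\ge g$, $\tilde m$ and $\tilde F\simeq F$ with $|d\tilde F|_{\tilde g}\le L/2$ and*
$$S(\tilde g,\tilde m)-P(|d\tilde F|_{\tilde g})-c|d\tilde F|_{\tilde g}^4\ \ge\ S(g,m)-P(|dF|_g).$$

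*Proof.* We choose $\eta$ small first, and then $\varepsilon$ small. The constants $C$, $c_i$ and those in $O(\cdot)$ depend only on $N\subset\mathbb R^K$, $\rho$ and $n$. Constants $C_\eta$ may also depend on $\eta$. No constant depends on $g$, $m$, $F$ or $\varepsilon$.

**Step 1: construction.** Put $g_0=g$. For $a=1,\dots,K$ in turn, apply Lemma 3 to $(g_{a-1},m)$, with profile $\varepsilon w$, to solve
$$J_a:=\operatorname{div}_mZ_a=\frac r\varepsilon\tan\frac{v^a}r,\qquad v^a=U^a-F^a\in\Big(-\frac{\pi r}2,\frac{\pi r}2\Big).$$
Let $g_a=g_{a-1}^+$. Finally set $\tilde g=g_K$ and $\tilde F=\Pi\circ U$. The maps $\Pi(F+tv)$ give a homotopy from $F$ to $\tilde F$.

Write
$$p_a=|dU^a|_{g_{a-1}},\qquad w_a=w(p_a),\qquad s_a=y_ap_a=|dU^a|_{g_a},\qquad s^2=\sum s_a^2 .$$
Then $z_a=\varepsilon w_as_a<1$. Either $w_a=A$ or $s_a\le p_*$, so $s_a\le1/(\varepsilon A)$ for small $\varepsilon$. Hence
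$$|dU|_{\tilde g}\le s,\qquad|d\tilde F|_{\tilde g}\le2s\le L/2.\tag{3.1}$$

By Lemma 1,
$$S(\tilde g,m)-S(g,m)\ge|J|^2+2\sum Z_a(J_a)+\mathcal E,\qquad \mathcal E=\varepsilon^2\sum w_a^2y_a^4\,|\nabla^2_{g_{a-1}}U^a|^2_{g_{a-1}}.\tag{3.2}$$
The equation gives $|v|\le\varepsilon|J|$ and
$$Z_a(J_a)=w_ay_a\big(1+\varepsilon^2r^{-2}J_a^2\big)\langle dU^a,dv^a\rangle_{g_{a-1}}.\tag{3.3}$$
We shall estimate
$$\mathcal G=S(\tilde g,m)-S(g,m)+P(|dF|_g)-P(|d\tilde F|_{\tilde g}).$$

**Step 2: a crude estimate, valid everywhere.** We have $Z_a(v^a)\ge-Z_a(F^a)\ge-L$. So the part of $2Z_a(J_a)$ containing $J_a^2$ is at least $-2\varepsilon Lr^{-2}J_a^2\ge-\frac12J_a^2$.

Put $\omega_a=y_adU^a-dF^a$. With norms taken in $g_{a-1}$,
$$2y_a\langle dU^a,dv^a\rangle=s_a^2-|dF^a|^2+|\omega_a|^2+2s_a^2(y_a^{-1}-1),$$
and $2(y_a^{-1}-1)\ge z_a^2=\varepsilon^2w_a^2s_a^2$.

If $w_a\neq A$, then $p_a\le p_*$. In that case, replacing $w_a$ by $A$ in $2w_ay_a\langle dU^a,dv^a\rangle$ costs at most
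$$2Ap_*(|\omega_a|+p_*)\le\tfrac A2|\omega_a|^2+C_\eta .$$
So in all cases
$$2Z_a(J_a)\ge-\tfrac12J_a^2+A\big(s_a^2-|dF^a|_g^2\big)+\tfrac A2|\omega_a|^2_{g_{a-1}}+\varepsilon^2A^3s_a^4-C_\eta .$$
Also $P(|dF|_g)\ge A|dF|_g^2-C_\eta$, and
$$P(|d\tilde F|_{\tilde g})\le A(1+C_0\varepsilon|J|)s^2\le As^2+\tfrac14|J|^2+\varepsilon^2A^2C_0^2s^4 .$$
Since $\sum s_a^4\ge s^4/K$ and $A\ge2KC_0^2$, we obtain
$$\mathcal G\ge\tfrac14|J|^2+\tfrac12\sum|\omega_a|^2_{g_{a-1}}+\mathcal E+\varepsilon^2s^4-C_\eta.\tag{3.4}$$

**Step 3: a sharp estimate for moderate gradients.** From now on, unmarked norms and derivatives refer to $g$. Put
$$p=|dU|,\qquad q=|dv|,\qquad\bar w=w(p),\qquad\theta=\eta+\varepsilon^{1/3},$$
$$\mathcal D=|J|^2+q^2+\varepsilon^2|\nabla^2U|^2+\varepsilon^2p^4 .$$
We work on $\Omega=\{p\le2\varepsilon^{-2/3}\}$. There $\varepsilon p\le2\theta$ and $\varepsilon q\le\varepsilon(p+L)\le C$.

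The symbols $\approx$ and $\gtrsim$ mean $=$ and $\ge$ up to an error $O(\theta\mathcal D)$. Each error below is bounded by $C\theta$ times a product of two of the quantities $|J|$, $q$, $\varepsilon|\nabla^2U|$, $\varepsilon p^2$.

Let $\zeta$ be the $\mathbb R^K$-valued 1-form with components $\zeta^a=w_adU^a$. Then $g_a-g_{a-1}=\varepsilon^2\zeta^a\otimes\zeta^a$. So the connections of $g_a$ and $g_{a-1}$ differ by $O(\varepsilon^2p|\nabla^2_{g_{a-1}}U|)$. By induction on $a$,
$$\begin{gathered}g_a=g+O(\varepsilon^2p^2),\qquad y_a=1+O(\varepsilon^2p^2),\qquad Z_a=\varepsilon(\zeta^a)^\sharp+O(\varepsilon^3p^3),\\ \nabla^2_{g_a}U=\nabla^2U+O(\varepsilon^2p^2|\nabla^2U|).\end{gathered}\tag{3.5}$$
Since $p_a\le p$, we have $0\le(\bar w-w_a)p_a\le\eta p_a\log(p/p_a)\le\eta p$. Together with $pw'\le\eta$, this gives
$$\begin{gathered}\zeta=\bar w\,dU+O(\eta p),\qquad p|d\bar w|+p_a|dw_a|=O(\eta|\nabla^2U|),\\ \nabla\zeta^a=w_a\nabla^2U^a+O(\eta|\nabla^2U|).\end{gathered}\tag{3.6}$$
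In particular $\mathcal E\approx\varepsilon^2|\nabla\zeta|^2$, and $|\nabla\zeta|\ge\frac12|\nabla^2U|$ for small $\eta$.

Let $e_i$ be a $g$-orthonormal basis. Let $\top$ and $\perp$ denote the components tangent and normal to $N$ at $F$. Put
$$t_i=dU(e_i)^\top,\qquad B_{ij}=\mathrm{II}(t_i,t_j),\qquad G_{ij}=\langle dU(e_i),dU(e_j)\rangle .$$
Since $dF$ is tangent to $N$,
$$|dU^\perp|\le\min(p,q),\qquad\zeta_i=\bar wt_i+O(\eta p+q),\qquad dF(e_i)=t_i+O(q).\tag{3.7}$$

*(i) Equalizing the coefficients $w_a$.* Let $Y_1=\sum(\bar w/w_a-1)J_aZ_a$. Then
$$\sum Z_a(J_a)+\operatorname{div}_mY_1=\sum\Big[\frac{\bar w}{w_a}Z_a(J_a)+\Big(\frac{\bar w}{w_a}-1\Big)J_a^2+J_aZ_a\Big(\frac{\bar w}{w_a}\Big)\Big].$$
By (3.3) and (3.5), the first terms sum to $\bar w\langle dU,dv\rangle+O(\varepsilon^2p^3q+\varepsilon^2pq|J|^2)$. The second terms are nonnegative. The third are $O(\eta\varepsilon|J||\nabla^2U|)$, by (3.6) and $|Z_a|=O(\varepsilon p_a)$. Thus
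$$2\sum Z_a(J_a)+2\operatorname{div}_mY_1\gtrsim2\bar w\langle dU,dv\rangle.\tag{3.8}$$

*(ii) Recovering the normal part of the Hessian.* For $x\in N$, define a trilinear form on $\mathbb R^K$ by
$$T_x(V_1,V_2,V_3)=\langle\mathrm{II}_x(V_1^\top,V_2^\top),V_3\rangle .$$
It vanishes when $V_3$ is tangent. Differentiating this fact along $N$ gives
$$(\partial_{t_i}T)(t_i,t_j,t_j)=-|B_{ij}|^2 .$$
With $\mathbf e_a$ the standard basis of $\mathbb R^K$, put
$$\beta_a=-\varepsilon\bar w^{-1}\sum_jT_F(\mathbf e_a,\zeta_j,\zeta_j),\qquad Y_2=\sum\beta_aZ_a .$$
By (3.7), $\beta_a=O(\varepsilon p(\eta p+q))$, so $\beta_aJ_a\approx0$.

Moreover $|d\beta_a|=O(\varepsilon p|\nabla^2U|+\varepsilon p^2(p+q))$. So in $Z_a(\beta_a)$ we may replace $Z_a$ by $\varepsilon(\zeta^a)^\sharp$. By (3.6) we may also ignore the derivative of $\bar w$. Therefore
$$\operatorname{div}_mY_2\approx-\frac{\varepsilon^2}{\bar w}\sum_{i,j}\Big[(\partial_{dF(e_i)}T)(\zeta_i,\zeta_j,\zeta_j)+T(\zeta_i,\nabla_i\zeta_j,\zeta_j)+T(\zeta_i,\zeta_j,\nabla_i\zeta_j)\Big].$$
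By (3.7), the three terms in the bracket equal $-\bar w^3|B_{ij}|^2$, $0$ and $\bar w^2\langle B_{ij},\nabla_i\zeta_j\rangle$, with total error $O\big((\eta p+q)(p^3+p|\nabla^2U|)\big)$. Hence
$$\mathcal E+2\operatorname{div}_mY_2\approx\varepsilon^2|\nabla\zeta-\bar wB|^2+\varepsilon^2\bar w^2|B|^2.\tag{3.9}$$

*(iii) The change of energy.* Since $\tilde g^{-1}=g^{-1}-\sum Z_a\otimes Z_a$,
$$|dU|^2_{\tilde g}=p^2-\varepsilon^2\bar w^2|G|^2+O(\theta\varepsilon^2p^4).$$
For $x\in N$, the map $d\Pi_x$ is the tangential projection. For tangent $V$ and arbitrary $v$ we have $\langle d^2\Pi_x(v,V),V\rangle=\langle v,\mathrm{II}(V,V)\rangle$. So for all $V\in\mathbb R^K$, Taylor's formula gives
$$|d\Pi_{x+v}V|^2=|V^\top|^2+2\langle v,\mathrm{II}(V^\top,V^\top)\rangle+O\big(|v||V||V^\perp|+|v|^2|V|^2\big).$$
Taking the trace with respect to $\tilde g$ gives $|d\tilde F|^2_{\tilde g}\le p^2+\Theta$, where
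$$\Theta=-\varepsilon^2\bar w^2|G|^2+2\langle v,\operatorname{tr}B\rangle+O\big(\theta\varepsilon^2p^4+|v|p\min(p,q)+|v|^2p^2+|v|\varepsilon^2p^4\big).$$
Because $|v|\le\min(C,\varepsilon|J|)$, the error term is $O(\theta\mathcal D)$, and $|\Theta|\le C\varepsilon p^2\sqrt{\mathcal D}$.

Suppose $p>0$. The derivative of $x\mapsto P(\sqrt x)$ is $w(\sqrt x)$, and $|w(\sqrt x)-\bar w|\le C|x-p^2|/p^2$ for all $x\ge0$. Thus
$$P(|d\tilde F|_{\tilde g})\le P(p)+\bar w\Theta+C\Theta^2/p^2\approx P(p)+\bar w\Theta .$$
If $p=0$, then $d\tilde F=0$ and $\Theta=0$, so the same conclusion holds.

The function $V\mapsto P(|V|)-|V|^2$ is convex. Hence
$$P(|dF|)\ge P(p)-2\bar w\langle dU,dv\rangle+q^2 .$$
Combining these estimates,
$$P(|dF|)-P(|d\tilde F|_{\tilde g})\gtrsim q^2-2\bar w\langle dU,dv\rangle+\varepsilon^2\bar w^3|G|^2-2\varepsilon\bar w|J||\operatorname{tr}B|.\tag{3.10}$$

*(iv) Summation.* Put $Y_0=Y_1+Y_2$. Adding (3.2), (3.8), (3.9) and (3.10) gives
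$$\begin{aligned}\mathcal G+2\operatorname{div}_mY_0\gtrsim{}&\big(|J|-\varepsilon\bar w|\operatorname{tr}B|\big)^2+q^2+\varepsilon^2|\nabla\zeta-\bar wB|^2\\&+\varepsilon^2\bar w^2\big(\bar w|G|^2+|B|^2-|\operatorname{tr}B|^2\big).\end{aligned}\tag{3.11}$$
Choose the $e_i$ so that the $t_i$ are mutually orthogonal, and sum only over nonzero $t_i$. The Gauss equation and the curvature hypotheses give
$$|\operatorname{tr}B|^2-|B|^2=\sum_{i\ne j}\sec(t_i,t_j)|t_i|^2|t_j|^2\le\sum_{i\ne j}\sec(t_i,t_j)|t_i|^4\le\rho\sum|t_i|^4\le\rho|G|^2 .$$
Since $\bar w\ge1$ and $|G|^2\ge p^4/n$, the last term of (3.11) is at least $(1-\rho)\varepsilon^2p^4/n$. As $|B|=O(p^2)$, the right side of (3.11) is at least a fixed positive multiple of $\mathcal D$. For small $\theta$ we conclude that
$$\mathcal G+2\operatorname{div}_mY_0\ge c_1\mathcal D\quad\text{on }\Omega.\tag{3.12}$$

**Step 4: patching.** Fix a cutoff $0\le\chi_0\le1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\chi=\chi_0(\varepsilon^{2/3}p)$ and $Y=\chi Y_0$. This vector field is smooth, because $w$ and $\chi_0$ are constant near $0$.

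On $\Omega$ we have $|Y_0|=O(\theta\varepsilon p\sqrt{\mathcal D})$ and $p|d\chi|=O(|\nabla^2U|)$. Therefore
$$\mathcal G+2\operatorname{div}_mY-|Y|^2_{\tilde g}\approx\chi(\mathcal G+2\operatorname{div}_mY_0)+(1-\chi)\mathcal G .$$
On $\Omega$ we also have $\omega_a=dv^a+O(\varepsilon^2p^3)$ and $p/2\le s\le p$. So (3.4) gives $\mathcal G\ge2c_2\mathcal D-C_\eta$ there. Where $\chi<1$ we have $\mathcal D\ge\varepsilon^{-2/3}$, and hence $\mathcal G\ge c_2\mathcal D$ for small $\varepsilon$. Together with (3.12), this gives, on $\Omega$,
$$\mathcal G+2\operatorname{div}_mY-|Y|^2_{\tilde g}\ge c_3\varepsilon^2s^4.\tag{3.13}$$

Outside $\Omega$ we have $Y=0$ and $s\ge\varepsilon^{-2/3}$. Indeed, if $s<\varepsilon^{-2/3}$, then every $z_a\le A\varepsilon^{1/3}$. For small $\varepsilon$ this forces $\tilde g\le4g$, so $p\le2s<2\varepsilon^{-2/3}$. Hence (3.4) gives (3.13) outside $\Omega$ as well.

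Finally apply Lemma 2 to $(\tilde g,m)$ and $Y$, and use (3.1). The proposition follows with $c=c_3\varepsilon^2/16$. ∎

**Proof of Theorem D.** Put
$$P_\lambda(t)=\lambda^{-2}P(\lambda t)=\int_0^t2xw(\lambda x)\,dx .$$
For $1<\lambda\le2$, the difference $w(\lambda x)-w(x)$ vanishes for $x\le\frac12$ and is always at most $\eta\log\lambda$. So $P_\lambda(t)-P(t)\le2\eta(\log\lambda)t^4$. Fix $\lambda\in(1,2]$ with $2\eta\log\lambda\le c$.

After scaling $g$, we may assume $|dF|_g\le\min(1,L)$. Then $P(|dF|_g)=|dF|_g^2$.

Start from $(g^{(0)},m_0,F_0)=(g,m,F)$. Suppose $|dF_j|_{g^{(j)}}\le L\lambda^{-j}$. Apply Proposition 4 to $\lambda^{-2j}g^{(j)}$ and scale back. We obtain $g^{(j+1)}\ge g^{(j)}$, $m_{j+1}$ and $F_{j+1}\simeq F_j$ with $|dF_{j+1}|_{g^{(j+1)}}\le L\lambda^{-j-1}$ and
$$S(g^{(j+1)},m_{j+1})-P_{\lambda^{j+1}}\big(|dF_{j+1}|_{g^{(j+1)}}\big)\ge S(g^{(j)},m_j)-P_{\lambda^j}\big(|dF_j|_{g^{(j)}}\big).$$
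Since $P_{\lambda^j}\ge0$, it follows that $S(g^{(j)},m_j)\ge S(g,m)-|dF|_g^2$ for every $j$. Stop when $L\lambda^{-j}\le\delta$. ∎

## 4. Closed manifolds

Let $N$ be admissible and $\epsilon>0$. Put
$$k_\epsilon=(1+\epsilon)\mathrm{Ric}_N+\epsilon g_N .$$
Locally $g_N$ is a product along the eigenspaces of $\mathrm{Ric}_N$, and $k_\epsilon$ rescales the factors by constants. So $\sec_{k_\epsilon}\ge0$ and $\mathrm{Ric}_{k_\epsilon}=\mathrm{Ric}_N\le k_\epsilon/(1+\epsilon)$. Thus Theorem D applies to $(N,k_\epsilon)$.

We also fix a chart $x$ of $N$ whose image contains the closed unit ball.

**Proof of Theorem B.** Suppose the inequality is strict somewhere. Then $-4\Delta_m+S-\operatorname{tr}_gF^*\mathrm{Ric}_N$ has positive first eigenvalue. By (2.2), we can change $m$ so that the inequality is strict everywhere. Hence $S-\operatorname{tr}_gF^*k_\epsilon\ge\sigma$ for some $\epsilon,\sigma>0$.

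Given $\ell>0$, Theorem D provides $(g',m',F')$ with $S(g',m')\ge\sigma$, such that $\Psi=\ell\,x\circ F'$ is 1-Lipschitz where $|\Psi|\le\ell$. Let $\ell'\in(\ell/2,\ell)$ be a regular value of $|\Psi|$. On $X=\{|\Psi|\le\ell'\}$, the map $\Psi$ has degree $\pm\deg F$. For large $\ell$ this contradicts (1.1).

If $F$ is 1-Lipschitz, then $\operatorname{tr}_gF^*\mathrm{Ric}_N\le R_N$. When $\mathrm{Ric}_N>0$, equality forces $dF$ to be an isometry. Taking $m=dV_g$ gives the remaining claims. ∎

**Proof of Corollary C.** Pull back the principal bundle $G\to G/G_0$ and its standard connection by $F$. Call the total space $\hat M$. Give it the connection metric $\hat g$ over $g$, with fibres isometric to $G_0$. The lift $\hat F:\hat M\to G$ is 1-Lipschitz and has the same degree as $F$.

Let $\mathcal F$ be the curvature of the connection. Since $|F^*\mathcal F|\le|\mathcal F|$, O'Neill's formula gives
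$$R_{\hat g}=R_g+R_{G_0}-\tfrac14|F^*\mathcal F|^2\ge R_N+R_{G_0}-\tfrac14|\mathcal F|^2=R_G .$$
Apply Theorem B to a component of $\hat M$ of nonzero degree. On it, $\hat F$ is a local isometry. This component surjects onto $M$, so $F$ is a local isometry. ∎

## 5. Bands

Let $N^{n-1}$ be admissible, let $F:M^n\to N$, and let $\partial M=\partial_-M\sqcup\partial_+M$. For a function $\mu$ on $M$, put
$$\mathcal Q(g,\mu)=R_g+\tfrac n{n-1}\mu^2-2|d\mu|-\operatorname{tr}_gF^*\mathrm{Ric}_N,\qquad\mathcal B(g,\mu)=H\mp\mu\ \text{ on }\partial_\pm M .$$

**Proposition 5.** *Let $M$ be compact and oriented, with $\deg(F|_{\partial_+M})\ne0$. Then $\mathcal Q$ and $\mathcal B$ cannot both be positive everywhere.*

*Proof.* Suppose they are. Extend $g$, $F$ and $\mu$ smoothly to the double of $M$. Use the profile $w\equiv1$ and the measure $dV_g$. Put $\lambda=\mu/(n-1)$ and
$$\mathcal J[U]=\operatorname{div}Z-\lambda(n-1+y^2).$$

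*Barriers.* Let $\varrho$ be the signed distance to $\partial_+M$, positive outside $M$. For small $\delta$ we have $\Delta\varrho>\mu$ on $\{-\delta\le\varrho\le0\}$.

Choose $\alpha:[-\delta,\delta]\to[-1,1]$ with $|\alpha|<1$ in the interior, $\alpha(\mp\delta)=\pm1$ and $\alpha'(\mp\delta)=0$. Define $\varphi$ by $\varphi'=\alpha/\sqrt{1-\alpha^2}$ and $\max\varphi=0$. Then $\varphi\to-\infty$ at both ends, and
$$\mathcal J[\varphi(\varrho)]=\alpha'+\alpha\Delta\varrho-\lambda(n-\alpha^2).$$
Take $\alpha$ so $C^1$-close to $1$ on $[-\delta,0]$ that this expression is positive there. By decreasing $\mu$ outside $M$, near this collar, we make it at least some $c_0>0$ on the whole collar. Do the same at $\partial_-M$, using the symmetry $(U,\mu)\mapsto(-U,-\mu)$.

For $\kappa>0$, solve $\mathcal J[U]=\kappa U$ on the double by Lemma 3. The function $U-\varphi(\varrho)$ has a minimum in the open collar. At that point $\kappa U\ge\mathcal J[\varphi(\varrho)]\ge c_0$. Hence $U\ge c_0/\kappa+\varphi(\varrho)$ on the collar. Arguing in the same way at $\partial_-M$, we get
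$$\pm U\ge c_0/\kappa-C\quad\text{on }\partial_\pm M,\tag{5.1}$$
with $C$ independent of $\kappa$.

*Curvature.* We have $J=\lambda(n-1+y^2)+\kappa U$. Apply Lemma 1, and then Lemma 2 with $Y=-\lambda y^2Z$, for which $|Y|^2_{g^+}=\lambda^2y^2z^2$. We obtain a measure $m^+$ with
$$\begin{aligned}S(g^+,m^+)&\ge R_g+(\mu+\kappa U)^2+2Z(\mu+\kappa U)-\lambda^2y^2+\frac{J^2}{n-1+y^2}\\&\ge R_g+\tfrac n{n-1}\mu^2-2|d\mu|-\tfrac{2n}{n-1}|\mu||\kappa U| .\end{aligned}$$
The second line uses $Z(U)\ge0$ and $J^2/(n-1+y^2)\ge\lambda^2(n-1+y^2)+2\lambda\kappa U$.

Since $\mathcal Q>0$ on $M$ and $g^+\ge g$, there are $\epsilon,\sigma>0$ and $c'\in(0,c_0)$, independent of $\kappa$, such that
$$S(g^+,m^+)-\operatorname{tr}_{g^+}F^*k_\epsilon\ge\sigma\quad\text{on }M\cap\{|U|\le\ell\},\qquad\ell=c'/\kappa .$$
By (5.1), for small $\kappa$ we have $\pm U>\ell$ on $\partial_\pm M$.

*Stretching.* Apply Theorem D on the double to $(g^+,m^+,F)$. We get $g'\ge g+dU^2$ with $S(g',m')\ge\sigma$ on $M\cap\{|U|\le\ell\}$. We can make $dF'$ so small that
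$$\Psi=\tfrac12\,(U,\ \ell\,x\circ F')$$
is 1-Lipschitz where $|\Psi|\le\ell/2$.

Let $\ell'\in(\ell/4,\ell/2)$ be a regular value of $|\Psi|$, and put $X=M\cap\{|\Psi|\le\ell'\}$. Regular level sets of $U|_M$ at values near $0$ are homologous to $\partial_+M$. So $\Psi|_X$ has degree $\pm\deg(F|_{\partial_+M})\neq0$. For small $\kappa$ this contradicts (1.1). ∎

To treat equality we use the conformal change formulas
$$\begin{aligned}e^{2\psi}\mathcal Q(e^{2\psi}g,e^{-\psi}\mu)&\ge\mathcal Q(g,\mu)-2(n-1)\Delta\psi-(n-1)(n-2)|d\psi|^2-2|\mu||d\psi|,\\ e^{\psi}\mathcal B(e^{2\psi}g,e^{-\psi}\mu)&=\mathcal B(g,\mu)+(n-1)\partial_\nu\psi .\end{aligned}\tag{5.2}$$

**Lemma 6.** *Let $M$ be connected, with compact and possibly empty boundary. Let $q,a\ge0$ on $M$ and $q_\partial\ge0$ on $\partial M$ be continuous, with $q$ and $q_\partial$ not both identically zero. For every compact $M_0\subset M$ there is $\psi\in C_c^\infty(M)$ such that*
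$$q-2(n-1)\Delta\psi-(n-1)(n-2)|d\psi|^2-a|d\psi|\ge0,$$
*with strict inequality on $M_0$, and $q_\partial+(n-1)\partial_\nu\psi>0$ on $\partial M$.*

*Proof.* First suppose $q>0$ on a closed interior ball $O$. Take a connected, relatively compact open set $V\supset M_0\cup O\cup\partial M$ with smooth frontier. Choose a Morse function $\vartheta$ on $\bar V$ that is positive on $V$, vanishes on the frontier with nonzero gradient, and has $\partial_\nu\vartheta<0$ on $\partial M$. After a diffeomorphism supported in the interior, all its critical points lie inside $O$.

Put $\psi_0=-e^{-j/\vartheta}$, extended by zero. Then
$$-\Delta\psi_0=j\vartheta^{-4}e^{-j/\vartheta}\big((j-2\vartheta)|d\vartheta|^2+\vartheta^2\Delta\vartheta\big),\qquad|d\psi_0|=j\vartheta^{-2}e^{-j/\vartheta}|d\vartheta| .$$
For large $j$ we have $-2(n-1)\Delta\psi_0>(a+1)|d\psi_0|$ on $V\setminus O$. Also $\partial_\nu\psi_0>0$ on $\partial M$. A small positive multiple of $\psi_0$ works.

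Otherwise $q_\partial>0$ on a closed boundary disc. Enlarge $M$ slightly across this disc, place $O$ in the added part, and restrict the resulting $\psi_0$ to $M$. A small positive multiple again works. ∎

Proposition 5, (5.2) and Lemma 6 with $M_0=M$ give the following.

**Corollary 7.** *In the setting of Proposition 5, let $M$ be connected. If $\mathcal Q\ge0$ and $\mathcal B\ge0$, then both vanish identically.*

### Proof of Theorem A

**Reduction to $\mathcal Q$ and $\mathcal B$.** For a function $\tilde h$ of $t$, write $\mathcal R[\tilde h]=2\tilde h'+\frac ED\tilde h^2$. The warped product formulas give
$$2\Lambda(\bar g,b)=R_N\xi^{-2}-\mathcal R[h].\tag{5.3}$$
Put $\omega=\frac\gamma{n-1}\log u$, $\hat g=e^{2\omega}g$ and $\mu[\tilde h]=e^{-\omega}\,\tilde h\circ\tau$. With norms taken in $g$,
$$\begin{aligned}e^{2\omega}\mathcal Q(\hat g,\mu[\tilde h])={}&2\Lambda(g,u)+\tfrac{\gamma D}{n-1}|d\log u|^2+\tfrac n{n-1}\tilde h^2\\&-2\big|\tilde h'\,d\tau-\tfrac\gamma{n-1}\tilde h\,d\log u\big|-\operatorname{tr}_gF^*\mathrm{Ric}_N .\end{aligned}$$
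The inequality $f^*\bar g\le g$ gives $|d\tau|\le1$ and $\operatorname{tr}_gF^*\mathrm{Ric}_N\le R_N\xi^{-2}$. Also $\frac n{n-1}-\frac\gamma{(n-1)D}=\frac ED$. So wherever $\tilde h'\le0$, the triangle inequality, (a) and (5.3) give
$$e^{2\omega}\mathcal Q(\hat g,\mu[\tilde h])\ge\mathcal R[\tilde h]-\mathcal R[h]+\tfrac{\gamma D}{n-1}\Big(|d\log u|-\frac{|\tilde h|}D\Big)^2.\tag{5.4}$$
In particular $\mathcal Q_0:=\mathcal Q(\hat g,\mu[h])\ge0$. By (b),
$$\mathcal B_0:=\mathcal B(\hat g,\mu[h])=e^{-\omega}\big(H+\gamma\partial_\nu\log u\mp h\big)\ge0 .$$
We claim that $\mathcal Q_0$ and $\mathcal B_0$ vanish identically. If $I$ is compact, this is Corollary 7.

**Singular ends.** Suppose $I$ has a singular end and the claim fails. Choose a compactly supported continuous function $q$ with $0\le q\le\mathcal Q_0$, such that $q$ and $\mathcal B_0$ are not both zero.

Choose a compact interval $[t_1,t_2]\subset I$ containing the closed ends, with $\operatorname{supp}q\subset M_0:=\tau^{-1}[t_1,t_2]$. Since $b$ is log-concave and tends to $0$ at singular ends, we may assume $h(t_1)>0$ if the lower end is singular, and $h(t_2)<0$ if the upper end is singular.

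Apply Lemma 6 to $\hat g$, with $q_\partial=\mathcal B_0$ and $a=2|\mu[h]|+1$. This gives a function $\psi$.

If the lower end is singular, put, for small $\delta>0$,
$$e_\delta(t)=\frac{\delta\,b(t)^{-E}}{1-\frac{\delta E}{2D}\int_t^{t_1}b^{-E}} .$$
This function satisfies $2e_\delta'+\frac ED(2he_\delta+e_\delta^2)=0$. Hence $\mathcal R[h+e_\delta]=\mathcal R[h]$, and $e_\delta'<0$ for $t\le t_1$.

Because $\int b^{-E}$ diverges, $e_\delta$ tends to $+\infty$ at some $t_\delta\in I$. As $\delta\to0$, the point $t_\delta$ moves continuously to $\inf I$. By Sard's theorem, there are arbitrarily small $\delta$ for which $t_\delta$ is a regular value of $\tau$.

Let $\tilde h=h+e_\delta$ on $(t_\delta,t_1]$, and cut $e_\delta$ off inside $[t_1,t_2]$ with a fixed cutoff. Treat a singular upper end symmetrically, so that $\tilde h\to-\infty$ there. Then $\tilde h\to h$ in $C^1_{\rm loc}(I)$ as the parameters tend to $0$.

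For small parameters we have $\mathcal Q(e^{2\psi}\hat g,e^{-\psi}\mu[\tilde h])\ge0$. This follows from (5.2) and three facts:

- On $\operatorname{supp}\psi$ we have $2|\mu[\tilde h]|\le a$.
- On $M_0$, the inequality of Lemma 6 is strict, and $\mathcal Q(\hat g,\mu[\tilde h])\to\mathcal Q_0\ge q$ uniformly.
- Outside $M_0$, (5.4) gives $\mathcal Q(\hat g,\mu[\tilde h])\ge0=q$.

Now cut $M$ along level sets of $\tau$ close to the blow-up values. These level sets have bounded mean curvature, because $\tau$ is proper and the blow-up values are regular. Meanwhile $\tilde h$ tends to $+\infty$ at the lower one and to $-\infty$ at the upper one.

We obtain a compact band with $\mathcal Q\ge0$ and $\mathcal B>0$. The degree of $F$ on its upper boundary is $\deg f\ne0$. So one of its components contradicts Corollary 7. This proves the claim.

**Equality.** Since $\mathcal B_0=0$, equality holds in (b). Since $\mathcal Q_0=0$, every inequality used in (5.4) with $\tilde h=h$ is an equality. So equality holds in (a), and, because $h'<0$,
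$$|d\tau|=1,\qquad\operatorname{tr}_gF^*\mathrm{Ric}_N=R_N\xi^{-2}.$$

Let $\gamma>0$. Then $|d\log u|=|h|/D$. Equality in the triangle inequality makes $h\,d\log u$ a nonnegative multiple of $d\tau$. Hence $d\log u=(h/D)\,d\tau=d\log(b\circ\tau)$, and $u$ is a constant multiple of $b\circ\tau$.

Finally, $g\ge d\tau^2+\xi^2F^*g_N$ and $|d\tau|=1$ imply $dF(\nabla\tau)=0$. If $\mathrm{Ric}_N>0$, the trace equality forces $\xi\,dF$ to be an isometry on $\ker d\tau$. Thus $f^*\bar g=g$. The map $f$ is proper and sends boundary to boundary and interior to interior, so it is a Riemannian covering. ∎
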